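# Faster Dynamic Programming in Every Dimension, with Savings Inverse Polylogarithmic in the Partition Rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alman, Turok, Yu and Zhang studied when a dynamic program with a low-rank tensor of transition costs can be beaten by a polynomial factor. We give one algorithm for all monotone min-plus recurrences, a class that contains their grid and interval recurrences. Suppose the recurrence has $m$ variables, its costs have partition rank $d$, and its numbers are polynomially bounded integers. Then its table can be computed in randomized time about $n^{m-1/\mathrm{poly}(m,\log d)}$ instead of $n^m$. The rank may grow with $n$.

Partition rank is at most slice rank, which is at most tensor rank. Even for tensor rank and two variables, the classical saving in the exponent is only $\Theta(1/d)$. A saving of $\omega(1/\log d)$ in our main subroutine would improve the best algorithm for Orthogonal Vectors.

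The main tool is an elementary algorithm that tabulates a sum of products of arrays in time nearly linear in its output. It also counts $k$-cliques in $h$-uniform hypergraphs in time $n^{k(1-1/\mathrm{poly}(h))}$.

## 1 Introduction

A dynamic program (DP) pays for every way of reaching every cell of its table. For example, the cheapest triangulation of a convex polygon with triangle costs $w$ is given by

$$T[i,j]=\min_{i<k<j}\{T[i,k]+T[k,j]+w[i,j,k]\}.\tag{1}$$

There are $n^2$ cells and about $n^3$ transitions. An arbitrary $w$ must be read in full. In applications, however, $w$ usually has a short description, and one may hope to skip most transitions. We study how simple $w$ must be for this to be possible.

### 1.1 Least Weight Subsequence Problems

Künnemann, Paturi and Schneider [KPS17] considered the recurrence $T[j]=\min_{i<j}\{T[i]+w[i,j]\}$, called $\mathsf{LWS}$. When $w$ has low rank $d$, they showed that it is subquadratically equivalent to finding a minimum inner product ($\mathsf{Min\text{-}IP}$). Geometric algorithms solve the latter in time $n^{2-\Theta(1/d)}$ [Yao82, AESW91].

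Alman, Turok, Yu and Zhang [ATYZ23] moved to higher dimensions. They studied recurrence (1), which they call $\mathsf{2D\ LWS}^{\mathsf{PT}}$, and shortest paths in a $k$-dimensional grid, called $\mathsf{kD\ LWS}$. For $\mathsf{kD\ LWS}$ with constant tensor rank they obtained a polynomial speedup by reducing to $\mathsf{Min\text{-}IP}$. They also gave lower bounds for slice rank 3 under the APSP conjecture, and for slightly superconstant tensor rank under SETH.

Both hypotheses have since fallen. Alman and Vassilevska Williams [AV26] gave a truly subcubic algorithm for APSP, and refutations of ETH, hence of SETH, were announced in [Cla26, OAI26]. Fischer [Fis26] then refuted the Hyperclique Hypothesis.

The Orthogonal Vectors (OV) conjecture still stands. It implies that integer $\mathsf{Min\text{-}IP}$ needs time $n^{2-o(1)}$ in every efficiently constructible superconstant dimension [SXY26]. So the saving should vanish as the rank grows. We ask how slowly it can vanish, for which notion of rank, and for which recurrences.

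### 1.2 Partition Rank

We use the following notion, due to Naslund [Nas20].

**Definition 1.1.** A tensor $w:[n]^m\to\mathbb Z$ has *partition rank at most $d$* if
$$w(x)=\sum_{l=1}^d a_l(x_{S_l})\,b_l(x_{[m]\setminus S_l})$$
for nonempty proper subsets $S_l$ of $[m]$. The integer arrays $a_l,b_l$ are given as input.

Slice rank is the case $|S_l|=1$. A tensor rank decomposition is in turn a special slice decomposition.

### 1.3 Monotone Recurrences

**Definition 1.2.** A *recurrence with $m$ variables* defines a table $T:[n]^k\to\mathbb Z\cup\{\infty\}$, where $k<m$, from an array of initial values and a fixed list of rules. A rule has variables $x_1,\dots,x_m\in[n]$ and consists of:

- the *head* $T[x_1,\dots,x_k]$;
- *body cells* $T[x_{\pi(1)},\dots,x_{\pi(k)}]$, each specified by a map $\pi:[k]\to[m]$;
- a *guard*, which is a conjunction of inequalities $x_a<x_b$;
- a *cost tensor* $w$.

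A *transition* is an assignment that satisfies the guard. Its value is $w(x)$ plus the sum of the body cells. Each cell equals the minimum of its initial value and the values of the transitions having it as head.

The recurrence is *monotone* if each of the $k$ axes can be oriented so that, in every transition, every body cell is strictly below the head in the product order.

The straightforward algorithm examines $O(n^m)$ transitions. Recurrence (1) is monotone with $m=3$, after reversing the first axis. The problem $\mathsf{kD\ LWS}$ is monotone with $m=k+1$.

### 1.4 Main Results and Proof Structure Overview

Throughout, $m$ is fixed, while $d$ and the weight bound $W$ may depend on $n$.

**Theorem 1.3.** *There is an absolute constant $C$ with the following property. Take any monotone recurrence with $m$ variables. Suppose each rule has at most $d$ body cells and a cost tensor of partition rank at most $d$. Let $W\ge n+d$ bound the absolute values of the finite input entries and finite table entries. Then the table can be computed with high probability in time*
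$$n^{m-\varepsilon}\,(d\log W)^{O(1)},\qquad \varepsilon=\big(m\log(2d\log_n W)\big)^{-C}.$$

**Corollary 1.4.** *For polynomially bounded integer inputs and constant tensor, slice or partition rank $d\geq2$:*

- *$\mathsf{kD\ LWS}$ can be solved in time $n^{k+1-1/\mathrm{poly}(k,\log d)}$;*
- *$\mathsf{2D\ LWS}^{\mathsf{PT}}$ can be solved in time $n^{3-1/\mathrm{polylog}(d)}$.*

*For every rank $d=2^{(\log n)^{o(1)}}$, both can be solved faster than the straightforward DP by a factor $2^{(\log n)^{1-o(1)}}$.*

The second result gives an explicit polynomial bound in Fischer's theorem.

**Theorem 1.5.** *For all constants $k>h\ge2$, the $k$-cliques of an $h$-uniform hypergraph can be counted in expected time $O(n^{k(1-\Omega(h^{-10}))})$. For polynomially bounded integer weights, the minimum weight of a $k$-clique can be found with high probability in time $n^{k(1-1/\mathrm{poly}(h))}$.*

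Fischer obtains some saving $\varepsilon_h>0$ by an induction that raises $h$ one step at a time. His consequence for weighted cliques assumes $k>2h$.

#### 1.4.1 The Proof

The proof has four parts.

1. **Sums of products.** We tabulate $\sum_\varphi\prod_{i\le r}F_{i,\varphi}$ in time nearly linear in the output, provided every factor is constant along a large subspace. We halve $r$ recursively. The subspaces may depend on $\varphi$, and this lets each halving lose only a constant factor in their dimension.
2. **Several moduli.** Testing an inner product modulo a small prime $p$ has low rank modulo a power of $p$. Combining such tests directly makes the required precision grow with every new prime. We avoid this by cutting each low-rank array into few compressible pieces and reducing the pieces separately.
3. **Minima.** We detect cheap transitions with a trigonometric filter. Its phases have a slowly varying part, and a part determined by residues modulo about $\log d$ small primes.
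4. **Scheduling.** Monotonicity lets us process almost all transitions in large batches.

#### 1.4.2 Ideas from Earlier Work

We write a diagonal sum as a product of two sums minus the off-diagonal terms, and arrange for those terms to be easier. This is the idea of the swap identity in [Fis26], which is related to [Cla26], and of Pan's trilinear aggregation [Pan80].

For two factors, Theorem 3.1 recovers Coppersmith's theorem that thin matrix products take nearly quadratic time [Cop82], with a worse constant. Lemma 4.1 is a variant of the decomposition behind the thin-product data structure of [AV26]. Algorithms for 3SUM without matrix multiplication appear in [CIMY26]. Modulus amplification goes back to Toda, Yao, and Beigel and Tarui [BT94], and was used for batch counting in [CW16]. Grouping candidates and testing a whole group at once follows [AWY15, ACW16].

#### 1.4.3 Limits of the Results

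We do not refute the OV conjecture, and we do not improve the $n^{2-1/O(\log c)}$ algorithm for OV in dimension $c\log n$ [AWY15]. Our main subroutine, Theorem 5.1, contains that problem and solves it with saving $1/\mathrm{polylog}(c)$. Its dependence on the rank is therefore within a polynomial of the best that is possible without a new OV algorithm.

Our algorithms need integer inputs, and their constants are impractical.

### 1.5 Organization

Section 2 fixes notation. Sections 3, 4 and 5 carry out the first three parts of the proof. Section 6 treats recurrences, and Section 7 gives the applications.

## 2 Preliminaries

We use a randomized word RAM. Logarithms are base 2. We write $e(\theta)=\exp(2\pi i\theta)$, and $\|\theta\|$ for the distance from $\theta$ to the nearest integer. The bracket $[\cdot]$ around a condition is its indicator.

### 2.1 Functions That Ignore a Subspace

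In Sections 2–4, functions are defined on $\mathbb F_2^N$ and take values in the Gaussian integers $\mathbb Z[i]$. They are given by procedures that evaluate them at a point. The notation $\tilde O$ hides factors polynomial in $N$ and in this evaluation time. To *tabulate* a function is to list all its values.

A function $F$ *ignores* a vector $\delta$ if $F(z+\delta)=F(z)$ for all $z$. It ignores a subspace if it ignores every vector in it. It ignores a set $E$ of coordinates if it ignores $\mathbb F_2^E$, the space of vectors supported on $E$. Subspaces are given by bases.

**Lemma 2.1.** *Suppose $G_\varphi$ ignores a subspace $D_\varphi$, and $\sum_\varphi 2^{-\dim D_\varphi}\le1$. Then $\sum_\varphi G_\varphi$ can be tabulated in time $\tilde O(2^N)$.*

*Proof.* The Walsh–Hadamard transform of $G_\varphi$ vanishes outside $D_\varphi^\perp$. On $D_\varphi^\perp$ it is $2^{\dim D_\varphi}$ times the transform of the induced function on $\mathbb F_2^N/D_\varphi$. Compute these small transforms, add them into one array, and invert. The final division by $2^N$ is exact. ∎

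### 2.2 Modulus Amplification

For $X\in\{0,1\}^L$ and $S\subseteq[L]$, write $X^S=\prod_{j\in S}X_j$.

**Lemma 2.2.** *Let $p$ be prime, $\kappa\ge1$ and $0\le c<p$. For $X\in\{0,1\}^L$ and $Y\in\{0,\dots,p-1\}^L$,*
$$[\langle X,Y\rangle\equiv c \pmod p]\ \equiv\sum_{|S|\le2\kappa p}X^S\,b_S(Y)\pmod{p^\kappa},$$
*where each $b_S(Y)$ can be computed in time $\mathrm{poly}(\kappa,p,L)$.*

*Proof.* Let
$$A(y)=\sum_{j=\kappa}^{2\kappa-1}\binom{2\kappa-1}{j}y^j(1-y)^{2\kappa-1-j}.$$
Then $y^\kappa$ divides $A(y)$, and $(1-y)^\kappa$ divides $1-A(y)$. By Fermat's little theorem, $g(v)=A(1-(v-c)^{p-1})$ is congruent to $[v\equiv c \pmod p]$ modulo $p^\kappa$. Its degree is at most $2\kappa p$.

The coefficient of $X^S$ in the multilinear expansion of $g(\langle X,Y\rangle)$ is
$$b_S(Y)=\sum_{S'\subseteq S}(-1)^{|S\setminus S'|}\,g\Big(\sum_{j\in S'}Y_j\Big).$$
To compute it, group the sets $S'$ by their sum. The signed group sizes are the coefficients of the polynomial $\prod_{j\in S}(y^{Y_j}-1)$. ∎

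We also use the Chernoff bound: a binomial variable with mean $\mu$ is below $\mu/2$ with probability at most $\exp(-\mu/8)$.

## 3 Sums of Products in Output Time

**Theorem 3.1.** *Let $r,\tau\ge1$ and $s\ge10\cdot400^{\lceil\log r\rceil}\tau$. Let $E_1,\dots,E_r\subseteq[N]$ be disjoint, and let $|\Phi|\le2^\tau$. For every $i\in[r]$ and $\varphi\in\Phi$, suppose $F_{i,\varphi}$ ignores a subspace $D_{i,\varphi}\subseteq\mathbb F_2^{E_i}$ of dimension at least $s$. Then*
$$\sum_{\varphi\in\Phi}\prod_{i=1}^rF_{i,\varphi}$$
*can be tabulated in expected time $\tilde O(2^N)$.*

The condition on $s$ holds whenever $s\ge4000r^9\tau$.

*Proof.* We induct on $\lceil\log r\rceil$. The case $r=1$ is Lemma 2.1. Let $r\ge2$, so that $s\ge4000\tau$, and put $r'=\lceil r/2\rceil$. If $r$ is odd, add $F_{r+1,\varphi}=1$ with $D_{r+1,\varphi}=D_{r,\varphi}$ and $E_{r+1}=\emptyset$. Set
$$U_\varphi=\prod_{j\le r'}F_{2j-1,\varphi},\qquad V_\varphi=\prod_{j\le r'}F_{2j,\varphi}.$$

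**Step 1: common coordinates.** Fix a set $Z$ of $\tau$ coordinates, and identify $\mathbb F_2^Z$ with $\mathbb F_2^\tau$. Replace each $D_{i,\varphi}$ by its subspace of vectors that vanish on $Z$. This has dimension at least $s-\tau$. Put $E'_j=(E_{2j-1}\cup E_{2j})\setminus Z$ and $\sigma=\lfloor s/2\rfloor$.

For each $j$, choose a linear map $\psi_j:\mathbb F_2^{E'_j}\to\mathbb F_2^\sigma$ that is surjective on every $D_{2j-1,\varphi}$ and every $D_{2j,\varphi}$. A random map fails on a given subspace with probability at most $2^{\sigma-s+\tau}$. There are at most $2^{\tau+1}$ subspaces, so a constant expected number of trials suffices. Extend $\psi_j$ to $\mathbb F_2^N$ by letting it ignore the other coordinates.

For each $c\in[\sigma]$, choose vectors
$$o_{jc}\in\mathbb F_2^{E'_j},\qquad a_{j\varphi c}\in D_{2j-1,\varphi},\qquad b_{j\varphi c}\in D_{2j,\varphi}$$
that $\psi_j$ maps to the $c$-th unit vector. The vector $o_{jc}$ does not depend on $\varphi$.

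**Step 2: a group for each $\varphi$.** Call $(\varphi,\gamma)$ a *label* if $\varphi\in\Phi$ and $0\ne\gamma\in\mathbb F_2^\tau$. Choose linear maps $L_\varphi:\mathbb F_2^\tau\to(\mathbb F_2^2)^\sigma$ with two properties.

- **(a)** For distinct labels $(\varphi,\gamma)$ and $(\varphi',\gamma')$, at least $\sigma/32$ indices $c$ have $L_\varphi(\gamma)_c=(1,0)$ and $L_{\varphi'}(\gamma')_c=(0,1)$.
- **(b)** For every label $(\varphi,\gamma)$, at least $\sigma/32$ indices $c$ have $L_\varphi(\gamma)_c=(1,1)$.

For independent random maps, the images of distinct labels are independent and uniform. This uses that distinct nonzero vectors over $\mathbb F_2$ are linearly independent. Hence each of the at most $2^{4\tau+1}$ conditions fails with probability at most $\exp(-\sigma/128)$. Since $\sigma\ge2000\tau$, all conditions hold with probability at least $1/2$. We check them directly and resample if needed.

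For any $\gamma\in\mathbb F_2^\tau$, write $L_\varphi(\gamma)_c=(\alpha_c,\beta_c)$ and define
$$\Lambda_{\varphi,\gamma}(z)=z+\sum_{j,c}\psi_j(z)_c\Big(\alpha_c(a_{j\varphi c}+o_{jc})+\beta_c(b_{j\varphi c}+o_{jc})\Big),\qquad T_{\varphi,\gamma}(z)=\Lambda_{\varphi,\gamma}(z)+\gamma .$$
All the added vectors lie in the kernel of every $\psi_j$. Therefore
$$\Lambda_{\varphi,\gamma}\Lambda_{\varphi,\gamma'}=\Lambda_{\varphi,\gamma+\gamma'},\qquad T_{\varphi,\gamma}T_{\varphi,\gamma'}=T_{\varphi,\gamma+\gamma'}.$$
The linear involution $\Lambda_{\varphi,\gamma}$ preserves each $\mathbb F_2^{E'_j}$. Also, $F\circ T_{\varphi,\gamma}$ ignores $\delta$ whenever $F$ ignores $\Lambda_{\varphi,\gamma}\delta$.

**Step 3: the identity.** Write $U_{\varphi,\gamma}=U_\varphi\circ T_{\varphi,\gamma}$, and likewise for $V$. Define
$$\bar U_\varphi=\sum_\gamma U_{\varphi,\gamma},\qquad \bar V_\varphi=\sum_\gamma V_{\varphi,\gamma},\qquad C_\varphi=\sum_{\gamma\ne\gamma'}U_{\varphi,\gamma}V_{\varphi,\gamma'},$$
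where $\gamma,\gamma'$ range over all of $\mathbb F_2^\tau$. Also define
$$U^*=\sum U_{\varphi,\gamma},\qquad V^*=\sum V_{\varphi,\gamma},\qquad C^*=\sum U_{\varphi,\gamma}V_{\varphi',\gamma'},$$
where the first two sums range over labels and the third over ordered pairs of distinct labels. Then
$$O_\varphi:=\bar U_\varphi\bar V_\varphi-C_\varphi=\sum_\gamma U_{\varphi,\gamma}V_{\varphi,\gamma},\qquad U^*V^*-C^*=\sum_\varphi\sum_{\gamma\ne0}U_{\varphi,\gamma}V_{\varphi,\gamma}.$$
Since $T_{\varphi,0}$ is the identity map,
$$\sum_\varphi U_\varphi V_\varphi=\sum_\varphi O_\varphi-U^*V^*+C^*.\tag{2}$$

**Step 4: the smaller instances.** We claim that each of $\bar U_\varphi,\bar V_\varphi,C_\varphi,U^*,V^*,C^*$ is a sum of at most $2^{4\tau}$ products of $r'$ factors, in which factor $j$ ignores a known subspace of $\mathbb F_2^{E'_j}$ of dimension at least $\sigma/32$.

For the sums of $U$'s or of $V$'s, use that $F_{i,\varphi}\circ T_{\varphi,\gamma}$ ignores $\Lambda_{\varphi,\gamma}D_{i,\varphi}$.

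In a term of $C^*$, take as factor $j$ the product
$$(F_{2j-1,\varphi}\circ T_{\varphi,\gamma})\,(F_{2j,\varphi'}\circ T_{\varphi',\gamma'}).$$
For each index $c$ given by (a), we have $\Lambda_{\varphi,\gamma}o_{jc}=a_{j\varphi c}$ and $\Lambda_{\varphi',\gamma'}o_{jc}=b_{j\varphi'c}$. So the factor ignores $o_{jc}$.

In a term of $C_\varphi$, take the same product with $\varphi'=\varphi$. Apply (b) to $\gamma+\gamma'$. For each resulting index $c$, put $\delta_c=\Lambda_{\varphi,\gamma}a_{j\varphi c}$. Then
$$\Lambda_{\varphi,\gamma}\delta_c=a_{j\varphi c},\qquad \Lambda_{\varphi,\gamma'}\delta_c=\Lambda_{\varphi,\gamma+\gamma'}a_{j\varphi c}=b_{j\varphi c}.$$
So the factor ignores $\delta_c$.

In both cases the ignored vectors are linearly independent, because $\psi_j$ maps them to distinct unit vectors. This proves the claim.

We have $\sigma/32\ge s/100\ge10\cdot400^{\lceil\log r'\rceil}\cdot4\tau$, so the induction hypothesis applies. We tabulate $U^*,V^*,C^*$ on all of $\mathbb F_2^N$. We tabulate $\bar U_\varphi,\bar V_\varphi,C_\varphi$ only on the subspace $\{z:z|_Z=0\}$, which has dimension $N-\tau$ and contains every $\mathbb F_2^{E'_j}$.

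**Step 5: adding the $O_\varphi$.** The function $O_\varphi$ is invariant under every $T_{\varphi,\gamma}$. We can therefore evaluate it at any $z$ by looking it up at $T_{\varphi,z|_Z}(z)$, which vanishes on $Z$.

Let $K=\bigcap_j\ker\psi_j$. On a fixed coset of $K$, the values $\psi_j(z)$ are constant. There $T_{\varphi,\gamma}$ is a translation by a vector of $K$ that is linear in $\gamma$ and equals $\gamma$ on $Z$. So on this coset $O_\varphi$ ignores a subspace of dimension $\tau$. Applying Lemma 2.1 to each coset tabulates $\sum_\varphi O_\varphi$ in total time $\tilde O(2^N)$. Now (2) gives the answer.

**Running time.** There are three recursive calls in dimension $N$ and at most $3\cdot2^\tau$ calls in dimension $N-\tau$. The other work is $\tilde O(2^N)$, since $4\tau\le N$. Each level thus multiplies the total output size by at most 6, and $6^{\lceil\log r\rceil}=N^{O(1)}$. A factor at any level is a product of at most $r$ original factors composed with affine maps. Its evaluation time and all bit lengths remain polynomial. ∎

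## 4 Combining Tests with Different Moduli

### 4.1 Cutting a Low-Rank Array into Few Pieces

The next lemma replaces $2^s$ products by roughly $2^u$ compressible pieces, where $u$ may be much smaller than $s$.

**Lemma 4.1.** *Let $8\le u\le s$ be powers of two. Let $X,Y\subseteq[N]$ be disjoint sets, each of size at least $2^{15}s^3/u^2$. Let $G=\sum_{l\le2^s}a_lb_l$, where the $a_l$ and $b_l$ are integer-valued, each $a_l$ ignores $Y$, and each $b_l$ ignores $X$. Then*
$$G=a^*b^*+\sum_{j=1}^JP_j,\qquad J\le129s^22^u,$$
*for integer-valued functions with these properties:*

1. *$a^*$ ignores $s$ coordinates of $Y$, and $b^*$ ignores $s$ coordinates of $X$.*
2. *$P_j\circ\Psi_j$ ignores $s$ coordinates of $X\cup Y$. Here $\Psi_j$ is an efficiently computable involution of $\mathbb F_2^N$ that reads and changes only coordinates in $X\cup Y$.*

*The involutions and the ignored sets can be chosen independently of $G$. Lookup tables for all these functions can be built in expected time $\tilde O(J2^{N-s})$.*

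*Proof.* Reserve sets $X_0\subseteq X$ and $Y_0\subseteq Y$ of size $20000s$ each. We perform $s/u$ rounds, each of which divides the number of products by $2^u$. At the start of a round, the remaining sum is
$$\sum_{g\le2^u}G_g,\qquad G_g=\sum_la_{g,l}b_{g,l}.$$
The $a$'s ignore all coordinates of $Y$ not used in earlier rounds, and the $b$'s ignore all such coordinates of $X$.

Put $\sigma=128s$. From the unused, unreserved coordinates, take chunks $x_1,\dots,x_\sigma$ in $X$ and $y_1,\dots,y_\sigma$ in $Y$, each of $8s/u$ coordinates. Take also a set $Z$ of $s$ further coordinates of $X$. All rounds together use at most $1025s^3/u^2$ coordinates of each of $X$ and $Y$, so there are enough.

Choose linear maps $L_g:\mathbb F_2^s\to\mathbb F_2^\sigma$. For distinct pairs $(g,\gamma)$ and $(g',\gamma')$ with $\gamma,\gamma'\ne0$, call $c$ *good* if $L_g(\gamma)_c=0$ and $L_{g'}(\gamma')_c=1$. We require at least $\sigma/8$ good indices for every two such pairs. Random maps fail with probability at most $2^{4s}\exp(-4s)<1/2$, and we can check the requirement directly.

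Let $T_{g,\gamma}$ add $\gamma$ on $Z$ and swap $x_c$ with $y_c$ whenever $L_g(\gamma)_c=1$. For fixed $g$ these maps form a group. Define
$$O_g=\sum_\gamma G_g\circ T_{g,\gamma},\qquad a'_l=\sum_{g,\ \gamma\ne0}a_{g,l}\circ T_{g,\gamma},\qquad b'_l=\sum_{g,\ \gamma\ne0}b_{g,l}\circ T_{g,\gamma}.$$
As in (2),
$$\sum_gG_g=\sum_gO_g-\sum_la'_lb'_l+\sum_l\ \sum_{\substack{(g,\gamma)\ne(g',\gamma')\\ \gamma,\gamma'\ne0}}(a_{g,l}\circ T_{g,\gamma})(b_{g',l}\circ T_{g',\gamma'}).\tag{3}$$

Each $O_g$ is a piece. Its involution swaps the chunks in the support of $L_g(z|_Z)$ and leaves $Z$ unchanged. This involution sends $z$ to $T_{g,z|_Z}(z^0)$, where $z^0$ is $z$ with $Z$ set to zero. Since $O_g$ is invariant under the group, its composition with the involution ignores $Z$.

A term in the last sum of (3) ignores $y_c$ for every good $c$. Indeed, the first factor leaves $y_c$ in a place that $a_{g,l}$ ignores, and the second moves it to a place that $b_{g',l}$ ignores.

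Split $[\sigma]$ into intervals of length $u$. Some interval contains $u/8$ good indices. Classify the term by one such set of $u/8$ indices. There are at most $\sigma2^u$ classes, and the sum of each class ignores $(u/8)(8s/u)=s$ coordinates. These sums are pieces, with the identity as involution.

The sum $\sum_l(-a'_l)b'_l$ passes to the next round. Its factors still ignore the unused coordinates of $Y$ and $X$, respectively. After the last round a single product $a^*b^*$ remains. The number of pieces is at most $(s/u)(1+\sigma)2^u\le129s^22^u$.

It remains to build the tables. A piece is determined by its values on a coordinate subspace of dimension $N-s$. It is a sum of at most $2^{5s}$ products of a function ignoring $Y_0$ and a function ignoring $X_0$. Theorem 3.1 with $r=2$ and $\tau=5s$ tabulates it there in time $\tilde O(2^{N-s})$. The functions $a'_l$ and $b'_l$ ignore $Y_0$ and $X_0$, respectively, so direct summation tabulates them in time $\tilde O(2^{N-20000s+3s})$. All integers have polynomially many bits. ∎

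### 4.2 Removing the Moduli

**Theorem 4.2.** *Let $|\Phi|\le2^\tau$. Let $s,u$ be powers of two with $s\ge4000(m+2r)^9\tau$ and $4\log s\le u\le s/4$. Let $E_1,\dots,E_m$ and $X_1,Y_1,\dots,X_r,Y_r$ be disjoint subsets of $[N]$, each of size at least $2^{15}s^3/u^2$. Let $q_1,\dots,q_r$ be integers with $2^{\tau+mP+1}<q_j\le2^s$. Suppose that for every $\varphi\in\Phi$:*

- *for $i\le m$, the function $F_{i,\varphi}$ ignores $E_i$ and satisfies $|F_{i,\varphi}|\le2^P$;*
- *for $j\le r$, the function $B_{j,\varphi}$ is $0/1$-valued, and is congruent modulo $q_j$ to a given sum of at most $2^s$ products $ab$ of integer-valued functions, where $a$ ignores $Y_j$ and $b$ ignores $X_j$.*

*Then $\sum_\varphi\prod_iF_{i,\varphi}\prod_jB_{j,\varphi}$ can be tabulated in expected time $\tilde O(2^{N+2ru})$.*

*Proof.* Apply Lemma 4.1 to the sum representing each $B_{j,\varphi}$. For fixed $j$, use the same involutions and ignored sets for all $\varphi$. This takes time $\tilde O(2^{\tau+2u+N-s})\le\tilde O(2^N)$.

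Reduce every piece, and both $a^*$ and $b^*$, into $\{0,\dots,q_j-1\}$. Write the results in binary. This gives
$$B_{j,\varphi}\equiv\sum_\nu2^{w_{j,\nu}}Q_{j,\nu,\varphi}\pmod{q_j}.\tag{4}$$
Each $Q_{j,\nu,\varphi}$ is either one bit of a piece, or the product of a bit of $a^*$ and a bit of $b^*$. In particular it is $0/1$-valued. The number of indices $\nu$ is at most $129s^32^u+s^2\le2^{2u}$.

For $0\le j\le r$, define
$$S_{\nu_1\dots\nu_j}=\sum_\varphi\prod_iF_{i,\varphi}\prod_{l\le j}Q_{l,\nu_l,\varphi}\prod_{l>j}B_{l,\varphi}.$$
We want the function with $j=0$.

First fix $\nu_1,\dots,\nu_r$, and change variables by the involutions belonging to these terms. For a term coming from $a^*b^*$, use the identity. The involutions act on disjoint sets of coordinates. They therefore commute, and each preserves the property of ignoring coordinates outside its own set.

After the change of variables, each summand is a product of at most $m+2r$ factors that ignore disjoint sets of at least $s$ coordinates. Theorem 3.1 tabulates the sum. Undoing the change of variables gives $S_{\nu_1\dots\nu_r}$. All choices together cost $\tilde O(2^{N+2ru})$.

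Now work backwards. By (4),
$$S_{\nu_1\dots\nu_{j-1}}\equiv\sum_\nu2^{w_{j,\nu}}S_{\nu_1\dots\nu_{j-1}\nu}\pmod{q_j}.$$
The left side has absolute value at most $2^{\tau+mP}<q_j/2$. So the congruence determines its real and imaginary parts exactly. This bound does not depend on $j$, because all the $Q$'s are $0/1$-valued. ∎

## 5 The Static Problem

An array on $[n]^m$ *omits* $x_i$ if it does not depend on $x_i$. The hypothesis below is weaker than having partition rank $d$, since $a_l$ and $b_l$ may share variables.

**Theorem 5.1.** *Let $m\ge2$ and $w=\sum_{l\le d}a_lb_l$. Suppose $a_l,b_l:[n]^m\to\mathbb Z\cap[-W,W]$, and $a_l$ omits $x_{i_l}$ while $b_l$ omits $x_{i'_l}$ for some $i_l\ne i'_l$. Put*
$$\lambda=\log\Big(2+\frac{d\log(2W)}{\log n}\Big).$$
*Then $\min_{x_m}w(x)$ can be computed for all $(x_1,\dots,x_{m-1})$ in time $n^{m-\varepsilon}(d\log(nW))^{O(1)}$, where $\varepsilon=(m\lambda)^{-C}$ and $C$ is an absolute constant. The error probability can be made any inverse polynomial in $n$.*

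By repeating values, assume $n=2^\ell$. For a parameter $t$, write $x=(z,f)$, where $f$ consists of the last $t$ bits of $x_m$ and $z\in\mathbb F_2^N$ consists of the other $N=m\ell-t$ bits. The $2^t$ points with a given $z$ form a *group*. A *cell* is a tuple $(x_1,\dots,x_{m-1})$.

The algorithm keeps an integer lower bound $\theta_0(x_1,\dots,x_{m-1})\ge-dW^2$ on each minimum. Put $v=w-\theta_0\ge0$. Write the entries of the $a_l$ and of $-\theta_0$ in two's complement. This gives
$$v(x)=\sum_{j=1}^LX_j(x)Y_j(x),\qquad X_j\in\{0,1\},\qquad L=O(d\log(2W)),\tag{5}$$
where each $Y_j$ is a signed power of two times some $b_l$ or times 1. Every index $j$ has a *type* $(i,i')$ with $i\ne i'$, such that $X_j$ omits $x_i$ and $Y_j$ omits $x_{i'}$.

### 5.1 A Filter for Small Values

Let $t\ge12$, $\eta=2^{-2t}$ and $Q=\eta^{-2}$. Define
$$K(\theta)=\cos^{2Q}(\pi\theta)=\sum_{|\xi|\le Q}k_\xi\,e(\xi\theta),\qquad k_\xi=4^{-Q}\binom{2Q}{Q+\xi}.$$
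The coefficients $k_\xi$ are nonnegative and sum to 1.

Given $\Delta>0$, draw $\alpha$ uniformly from $[\eta/(20\Delta),\eta/(10\Delta)]$. Round it to a dyadic rational, finely enough that every $\alpha v(x)$ changes by at most $\eta/10$.

**Lemma 5.2.** *Fix a group $z$, and let $\Sigma(z)=\sum_fK(\alpha v(z,f))$.*

1. *If some $v(z,f)\le\Delta$, then $\Sigma(z)\ge0.6$.*
2. *If all $v(z,f)\ge40t\Delta$, then $\Sigma(z)\le0.1$ with probability at least $0.9$.*

*Proof.* If $v\le\Delta$, then $\|\alpha v\|\le\eta/5$. Hence $K(\alpha v)\ge1-\pi^2/25>0.6$. The other terms are nonnegative.

Suppose $v\ge40t\Delta$. Before rounding, $\alpha v$ is uniform on $[y,2y]$ for some $y\ge2t\eta$. If $2y\le1-2t\eta$, then always $\|\alpha v\|\ge2t\eta$. Otherwise $y\ge1/3$, and
$$\Pr[\|\alpha v\|<2t\eta]\le4t\eta(y+2)/y\le28t\eta.$$
The union bound over the group is $28t2^{-t}<0.1$. Outside this event, every rounded value satisfies $\|\alpha v\|\ge t\eta$. Then
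$$K(\alpha v)\le(1-4t^2\eta^2)^Q\le\exp(-4t^2),$$
and the sum is at most $0.1$. ∎

### 5.2 Evaluating the Filter

**Lemma 5.3.** *Let $\rho=\lceil\log(8+L/t)\rceil$ and $H=m\rho$. There is an absolute constant $c_0$ such that, if*
$$H^{c_0}\log\ell\le t\le\ell/H^{c_0},\tag{6}$$
*then $\Sigma$ can be tabulated with additive error at most $0.1$ in expected time $n^m2^{-t/2}(d\log(nW))^{O(1)}$.*

*Proof.* Let $M$ be the product of the first $\rho$ primes. Then $M\ge2^\rho\ge\max(8,L/t)$, and each of these primes is $O(\rho^2)$.

**Splitting the phases.** For each frequency $\xi$, write
$$\xi\alpha Y_j\equiv g_j/M+\epsilon_j\pmod1,\qquad g_j\in\{0,\dots,M-1\},\quad0\le\epsilon_j<1/M.$$
Both $g_j$ and $\epsilon_j$ omit the same variable as $Y_j$. By (5),
$$e(\xi\alpha v)=e\Big(\frac1M\sum_jX_jg_j\Big)\sum_{S\subseteq[L]}\prod_{j\in S}X_j\,(e(\epsilon_j)-1).\tag{7}$$

We have $|e(\epsilon_j)-1|\le2\pi/M<1$. The terms with $|S|=h$ therefore contribute at most
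$$\binom Lh(2\pi/M)^h\le(18t/h)^h$$
in absolute value. Dropping all sets with $|S|>36t$ changes (7) by at most $2^{-36t}$, and changes $\Sigma(z)$ by at most $2^{-35t}$.

For the first factor of (7), guess a residue $c_y\in\mathbb Z_M$ for each type $y$. By the Chinese remainder theorem, that factor equals
$$\sum_{c}e\Big(\frac1M\sum_yc_y\Big)\prod_y\prod_{p\mid M}\Big[\sum_{j\text{ of type }y}X_jg_j\equiv c_y\pmod p\Big].$$

**Putting the sum in the form of Theorem 4.2.** Let $\varphi=(f,\xi,S,c)$, with $|S|\le36t$. We use the bound
$$\binom L{\le h}\le(3+3L/h)^h.\tag{8}$$
It shows that the number of indices $\varphi$ is at most $2^\tau$ for some $\tau$ with $t\le\tau\le tH^{O(1)}$.

The summand for $\varphi$ is a product of $r\le m^2\rho$ indicators $B_{j,\varphi}$, one for each type and prime, and the weight
$$k_\xi\;e\Big(\frac1M\sum_yc_y\Big)\prod_{j\in S}X_j\,(e(\epsilon_j)-1).$$
Every factor of the weight has absolute value at most 1 and omits a variable. Collect them into functions $F_{1,\varphi},\dots,F_{m,\varphi}$, where $F_{i,\varphi}$ omits $x_i$.

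Put $P=\tau+\lceil\log m\rceil+10$. Approximate each $F_{i,\varphi}$ within $2^{1-P}$ by an element of $2^{-P}\mathbb Z[i]$, using a deterministic procedure so that the result still omits $x_i$. The total error is at most $2^\tau\cdot4m2^{-P}\le2^{-8}$. After scaling by $2^P$, these functions take values in $\mathbb Z[i]$ of absolute value at most $2^{P+1}$. The coefficients $k_\xi$ can be precomputed in time $2^{O(t)}\le n$.

Apply Lemma 2.2 to each indicator, with $\kappa=\tau+m(P+1)+2$ and the $g_j$ reduced modulo $p$. For an indicator of type $(i,i')$, this gives a representation modulo $q=p^\kappa$ as a sum of products $ab$, where $a$ omits $x_i$ and $b$ omits $x_{i'}$. The modulus is large enough for Theorem 4.2 with the bound $2^{P+1}$. By (8), both $\log q$ and the logarithm of the number of products are at most $tH^{O(1)}$.

**Parameters.** Let $u$ be the largest power of two that is at most $t/(4r)$. Let $s$ be the least power of two that is at least $4000(m+2r)^9\tau$ and at least all the logarithms just mentioned. Then $s\le tH^{O(1)}$, $u\le s/4$, and $2^{15}s^3/u^2\le tH^{O(1)}$.

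Every variable has at least $\ell/2$ of its bits in $z$. For large $c_0$, the upper bound in (6) lets us divide these bits into $m+2r$ disjoint sets of size at least $2^{15}s^3/u^2$. Give each $F_i$ its own set of bits of $x_i$. Give each indicator of type $(i,i')$ its own set of bits of $x_i$ and its own set of bits of $x_{i'}$. The lower bound in (6) gives $u\ge4\log s$.

Theorem 4.2 now applies. It takes time $\tilde O(2^{N+2ru})$, and $N+2ru\le m\ell-t/2$. ∎

### 5.3 Finding the Minima

*Proof of Theorem 5.1.* Let $C_1$ be a large absolute constant and $C=4C_1$. If $\ell\le(m\lambda)^C$, then $n^\varepsilon\le2$ and exhaustive search meets the bound.

Otherwise put $t=\lfloor\ell/(m\lambda)^{C_1}\rfloor$. Then $L/t=O(2^\lambda(m\lambda)^{C_1})$, so $\rho=O(C_1m\lambda)$. Since $m\lambda\ge2$, a large enough $C_1$ gives
$$H^{c_0}\le(m\lambda)^{C_1}\le\ell^{1/4}.$$
Also $t\ge\ell^{3/4}/2$. Thus (6) holds, $t\ge12$, and $2^{t/2}\ge n^\varepsilon$.

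We maintain a common number $R$ such that every cell satisfies
$$\theta_0\le\min_{x_m}w<\theta_0+R.$$
Initially $\theta_0=-dW^2$ and $R=2dW^2+1$.

In one step, put $\Delta=R/(80t)$. Run Lemma 5.3 for $O(\log(nd\log 2W))$ independent choices of $\alpha$. Flag a group if the real part of its estimate is at least $0.35$ in every run. By Lemma 5.2, a group containing a value $v\le\Delta$ is always flagged. With high probability, every flagged group contains a value $v<R/2$.

If a cell has a flagged group, leave its $\theta_0$ unchanged. Otherwise increase its $\theta_0$ by $\lfloor\Delta\rfloor+1$. In both cases the invariant holds with $R-\Delta$ in place of $R$.

After $O(t\log(2dW))$ steps we have $R\le1$, so $\theta_0$ is the minimum. Standard restarts turn the expected running time into a worst-case bound, with a negligible increase in the error probability. ∎

## 6 Monotone Recurrences

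*Proof of Theorem 1.3.* Partition $[n]$ into intervals of length $B=\lceil\sqrt n\rceil$. The last interval may be shorter; in calls to Theorem 5.1 we pad it by repeating a value.

A *block* of the table is a product of $k$ intervals. A *box* of assignments is a product of $m$ intervals. Call a box *generic* if its intervals are pairwise distinct. Only $O(n^{m-1}B)$ assignments lie outside generic boxes.

Process the blocks in an order that extends the product order from Definition 1.2. For the current block, consider each rule and each generic box whose first $k$ intervals form that block.

The guard is either true throughout the box or false throughout it. Suppose it is true. By monotonicity, each body cell lies in a block that is at most the current block. Its map $\pi$ is not the identity, since the body cell differs from the head. The intervals are distinct, so its block differs from the current one. Hence all body cells of the box have already been computed.

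Each body cell omits a variable because $k<m$, and it can be written as a product with the constant 1. So the value of a transition has the form required by Theorem 5.1, with at most $2d$ terms. Replace infinite table entries by $10dW^2$, and interpret results above $5dW^2$ as infinite. This is correct because finite transition values have absolute value at most $2dW^2$.

Apply Theorem 5.1 to the box. Minimize its output directly over any remaining variables outside the head, and use the results to update the current block.

After all generic boxes for this block are done, visit its cells in an order extending the product order. For each cell, evaluate directly the transitions that lie outside generic boxes. Their body cells are final by this point, so the cell receives its correct value.

Each call to Theorem 5.1 has $\lambda=O(\log(2d\log_nW))$. Let $\varepsilon'$ be the resulting saving. There are $O((n/B)^m)$ calls, so the total time is
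$$\Big((n/B)^mB^{m-\varepsilon'}+n^{m-1}B\Big)(d\log W)^{O(1)}.$$
Enlarging $C$ gives the stated bound. A union bound over the calls gives correctness with high probability. ∎

## 7 Applications

### 7.1 Grid and Interval Recurrences

*Proof of Corollary 1.4.* The problem $\mathsf{kD\ LWS}$ has one rule for each axis $a\in[k]$. Its guard is $x_{k+1}<x_a$, and its body cell is the head with $x_a$ replaced by $x_{k+1}$. The problem $\mathsf{2D\ LWS}^{\mathsf{PT}}$ has the single rule (1).

Both recurrences are monotone. Each finite table entry is a sum of $O(kn)$ costs. A tensor rank decomposition becomes a partition decomposition when we multiply all but one factor of each term. This multiplies $\log W$ by at most $k$.

Now apply Theorem 1.3. If $d=2^{(\log n)^{o(1)}}$, then $\varepsilon=(\log n)^{-o(1)}$ and the factor $(d\log W)^{O(1)}$ is only $2^{(\log n)^{o(1)}}$. ∎

The theorem also covers recurrences on several intervals. One example is the wrapping rule
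$$T[i,j,k,l]=\min_{i<p<j<k<q<l}\{T[i,p,q,l]+T[p,j,k,q]+w[i,j,k,l,p,q]\},$$
of the kind used in parsing with gaps. It is monotone after reversing the first and third axes. For constant partition rank $d$ and polynomially bounded entries, it takes time $n^{6-1/\mathrm{polylog}(d)}$.

### 7.2 Inner Products and Distances

Take $m=2$ in Theorem 5.1. The squared distances between two sets of points in $\mathbb Z^d$ form a matrix of rank at most $d+2$. So for fixed $d\ge2$ and polynomially bounded coordinates, $\mathsf{Min\text{-}IP}$, bichromatic closest pair and furthest pair take time $n^{2-1/\mathrm{polylog}(d)}$.

For Boolean vectors of dimension $c\log n$, we have $\lambda=\log(2+c)$. This gives saving $1/\mathrm{polylog}(c)$ for minimum and maximum inner product. It contains the OV problem, as claimed in Section 1.4.3.

### 7.3 Hypercliques

*Proof of Theorem 1.5.* Put $m=h+1$ and $g=\lfloor k/m\rfloor$, so that $g\ge k/(2m)$. Enumerate $k-mg$ of the vertices. Group the others into $m$ variables, each ranging over $n^g$ tuples. Each hyperedge involves at most $h$ of these variables.

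The number of ordered cliques is therefore a sum of the form $\sum_x\prod_{i\le m}A_i(x)$, where the $0/1$ array $A_i$ omits $x_i$. Tuples with repeated vertices are treated as non-edges. Pad each range to size $2^\ell$ with zero entries.

Let $\varphi$ be the last $\tau=\lfloor\ell/(8000m^9)\rfloor$ bits of $x_m$. For fixed $\varphi$, the $m$ factors ignore disjoint sets of at least $\ell/2\ge4000m^9\tau$ coordinates. Theorem 3.1 tabulates the sum over $\varphi$ in time $\tilde O(2^{m\ell-\tau})$. Adding the entries of the table gives the count. The saving in the exponent of $n$ is $\Omega(g/m^9)=\Omega(k/h^{10})$.

For the weighted problem, give non-edges a prohibitively large weight. The weight of a tuple is then $\sum_{i\le m}A_i(x)$, where $A_i$ omits $x_i$. Apply Theorem 5.1 with $d=m$. ∎

## References

- **[ACW16]** J. Alman, T. M. Chan, R. Williams. Polynomial representations of threshold functions and algorithmic applications. FOCS 2016.
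- **[AESW91]** P. K. Agarwal, H. Edelsbrunner, O. Schwarzkopf, E. Welzl. Euclidean minimum spanning trees and bichromatic closest pairs. *Discrete Comput. Geom.*, 1991.
- **[ATYZ23]** J. Alman, E. Turok, H. Yu, H. Zhang. Tensor ranks and the fine-grained complexity of dynamic programming. arXiv:2309.04683.
- **[AV26]** J. Alman, V. Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783.
- **[AWY15]** A. Abboud, R. Williams, H. Yu. More applications of the polynomial method to algorithm design. SODA 2015.
- **[BT94]** R. Beigel, J. Tarui. On ACC. *Comput. Complexity*, 1994.
- **[CIMY26]** T. M. Chan, R. Itakura, Z. Ma, Y. Yu. 3SUM made simpler (without matrix multiplication), $k$-SUM hypothesis refuted for odd $k$, and real 3SUM/APSP derandomized. arXiv:2610.42012.
- **[Cla26]** Claude (Anthropic). A $2^{o(n)}$ time algorithm for 3-SAT. Preprint, October 2026.
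- **[Cop82]** D. Coppersmith. Rapid multiplication of rectangular matrices. *SIAM J. Comput.*, 1982.
- **[CW16]** T. M. Chan, R. Williams. Deterministic APSP, orthogonal vectors, and more: quickly derandomizing Razborov–Smolensky. SODA 2016.
- **[Fis26]** N. Fischer. The Hyperclique Hypothesis is false. arXiv:2611.03880.
- **[KPS17]** M. Künnemann, R. Paturi, S. Schneider. On the fine-grained complexity of one-dimensional dynamic programming. ICALP 2017.
- **[Nas20]** E. Naslund. The partition rank of a tensor and $k$-right corners in $\mathbb F_q^n$. *J. Combin. Theory Ser. A*, 2020.
- **[OAI26]** OpenAI. The exponential time hypothesis is false. Preprint, October 2026.
- **[Pan80]** V. Pan. New fast algorithms for matrix operations. *SIAM J. Comput.*, 1980.
- **[SXY26]** B. Saha, Y. Xu, C. Ye. Furthest pair requires quadratic time in superconstant dimension under SETH. arXiv:2606.25887.
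- **[Yao82]** A. C. Yao. On constructing minimum spanning trees in $k$-dimensional spaces and related problems. *SIAM J. Comput.*, 1982.
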